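\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\mR}{\mathbf{R}}
\newcommand{\mC}{\mathbf{C}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\br}[1]{\langle #1 \rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\tr}{\mathrm{tr}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\title[Inverse problems in weakly birefringent media]{Inverse problems for the Maxwell equations in weakly birefringent media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that boundary measurements on a band of frequencies determine an anisotropic permittivity and an independent anisotropic permeability, up to a single change of coordinates, provided that the birefringence is small and the light rays escape without forming loops. The coefficients are smooth, and need not be analytic, generic, or close to constants. We also obtain H\"older stability in the time domain. The proofs combine a linearized boundary control argument with a backscattering estimate that does not depend on how the characteristic variety splits.
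\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact, connected, oriented $3$-manifold with smooth nonempty boundary. An electromagnetic field of frequency $\omega$ in $M$ is a pair of complex $1$-forms $E,H$ satisfying
\begin{equation} \label{maxwell}
\left\{ \begin{array}{rl}
dE &\!\!\!= i\omega \mu H, \\
dH &\!\!\!= -i\omega \eps E.
\end{array} \right.
\end{equation}
The permittivity $\eps$ and the permeability $\mu$ are smooth real bundle maps from $1$-forms to $2$-forms. They are symmetric and positive, in the sense that $E' \wedge \eps E = E \wedge \eps E'$ and $E \wedge \eps E > 0$ for real $E \neq 0$, and likewise for $\mu$. We call $m = (\eps,\mu)$ a \emph{medium}, and give the set of media the $C^{\infty}$ topology. No relation between $\eps$ and $\mu$ is assumed.

Let $i^*$ denote pullback to $\partial M$. Away from a discrete set of resonances, a solution of \eqref{maxwell} is determined by $i^*E$, which can be prescribed freely (see Appendix \ref{sec:wellposedness}). This defines the admittance map
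\begin{equation*}
\Lambda_m(\omega): i^* E \mapsto i^* H.
\end{equation*}
We say that $\Lambda_{m_1} = \Lambda_{m_2}$ \emph{on a band} if equality holds on a set of nonresonant frequencies with an accumulation point in $(0,\infty)$. Two media are \emph{equivalent} if $F^* m_2 = m_1$ for a diffeomorphism $F$ of $M$ fixing $\partial M$ pointwise. Equivalent media have the same admittance maps, and the anisotropic inverse problem asks whether the converse is true.

If $\lambda_-(x)$ and $\lambda_+(x)$ are the extreme eigenvalues of $\eps^{-1}\mu$ at $x$, we define the \emph{birefringence} of $m$ by
\begin{equation*}
b(m) = \max_{x \in M} \frac{\lambda_+(x)}{\lambda_-(x)} - 1.
\end{equation*}
One has $b(m) = 0$ exactly when
\begin{equation} \label{scalar}
\eps = \alpha^{-1} *_g, \qquad \mu = \alpha *_g
\end{equation}
for a Riemannian metric $g$ and a positive function $\alpha$. Such a medium has \emph{scalar impedance}, and waves of both polarizations travel along the geodesics of $g$. The anisotropic uniqueness theorems of Kenig, Salo and Uhlmann \cite{KSU} and of Kurylev, Lassas and Somersalo \cite{KLS} both assume \eqref{scalar}. This imposes five equations at every point, and it is destroyed by arbitrarily small perturbations of the medium. We will replace these equations by an inequality, under the following condition on the rays.

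\begin{definition}
A medium with scalar impedance is \emph{loop-free} if $(M,g)$ is a domain in a complete oriented Riemannian $3$-manifold without boundary, and there is $T > 0$ such that every unit speed geodesic with $\gamma(0) \in M$ satisfies
\begin{equation*}
\gamma(t) \notin M \ \text{ for } \abs{t} \geq T, \qquad \gamma(t) \neq \gamma(0) \ \text{ for } t \neq 0.
\end{equation*}
\end{definition}

The condition holds for all compact domains in Euclidean space or in a Cartan--Hadamard manifold. It holds for simple manifolds and their subdomains, as one sees by attaching an end with metric $dr^2 + h_r$, where $\partial_r h_r > 0$. It also holds for compact domains in the product of a line and a simple surface. Conjugate points are not excluded, $\partial M$ need not be convex or connected, and $\alpha$ is arbitrary.

Our first result is a global uniqueness theorem. The compact set in it stands for a priori bounds on the derivatives of the coefficients and on their smallest eigenvalues.

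\begin{thm} \label{thm:main}
Let $\mathcal{K}$ be a compact set of media on $M$ whose members with scalar impedance are loop-free. There is $\eta > 0$ with the following property. If $m_1, m_2 \in \mathcal{K}$ satisfy $b(m_1), b(m_2) \leq \eta$, and if $\Lambda_{m_1} = \Lambda_{m_2}$ on a band, then $m_1$ and $m_2$ are equivalent.
\end{thm}

When $M$ is a domain in $\mR^3$, the coefficients are positive definite symmetric matrix functions, and \eqref{maxwell} reads $\nabla \times E = i\omega\mu H$, $\nabla \times H = -i\omega\eps E$. The second result concerns the situation usual in optics, where only the permittivity is anisotropic. In this case there is no ambiguity at all.

\begin{thm} \label{thm:main2}
In the setting of Theorem \ref{thm:main}, suppose that $M \subseteq \mR^3$ and that $\mu_1$ and $\mu_2$ are scalar functions times the identity matrix. Then $\eps_1 = \eps_2$ and $\mu_1 = \mu_2$ in $M$.
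\end{thm}

We are not aware of an earlier published theorem that determines independent, smooth, non-analytic tensors $\eps$ and $\mu$ in the interior. Our results do not settle the general problem: they say nothing about large birefringence or trapping geometries, and they use more than one frequency.

Birefringence changes the principal symbol, so its effect is large at frequencies above $1/b(m)$, however small $b(m)$ may be. The two sheets of the characteristic variety meet along the optic axes, and they coincide over the set where $\lambda_+ = \lambda_-$, which can be an arbitrary closed set. For such a system we have neither a parametrix nor the unique continuation theorem on which \cite{KLS} rests. The proof avoids both, and consists of the following steps.

\begin{enumerate}
\item[1.] We fix the coordinates by an elliptic gauge condition, and derive an integral identity for the difference of two media.
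\item[2.] We solve the linearized problem at a medium with scalar impedance, for arbitrary distributional perturbations of both tensors.
\item[3.] We show that wave packets in nearby birefringent media stay near geodesics, uniformly in the frequency.
\item[4.] We send two packets in opposite directions through a point. Their product is concentrated on the scale of one wavelength, where the coefficients are almost constant.
\item[5.] Given a sequence of pairs violating uniqueness, we normalize their differences. By Step 2 these tend to zero weakly, so they concentrate on a small scale. Step 4 rules this out.
\end{enumerate}

This argument gives a quantitative local result, from which the theorems above follow. To state it, let $R_m: i^*E \mapsto i^*H$ be the response operator of the system
\begin{equation} \label{maxwell_time}
\eps \partial_t E = dH, \qquad \mu \partial_t H = -dE,
\end{equation}
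for fields vanishing at large negative times. For $\tau > 0$ put
\begin{equation*}
e_{\tau}(m_1,m_2) = \sup \,\norm{(R_{m_1} - R_{m_2}) \phi}_{L^2((0,\tau) \times \partial M)},
\end{equation*}
where the supremum is over smooth boundary data $\phi$ with compact support in $(0,\infty) \times \partial M$ and $\norm{\phi}_{C^3} \leq 1$.

\begin{thm} \label{thm:stability}
Let $m_0$ be a loop-free medium with scalar impedance. There are a neighborhood $\mathcal{U}$ of $m_0$ in the set of all media, and constants $C, \tau, \kappa > 0$, such that for any $m_1, m_2 \in \mathcal{U}$ one has
\begin{equation*}
\norm{F^* m_2 - m_1}_{C^0(M)} \leq C e_{\tau}(m_1,m_2)^{\kappa}
\end{equation*}
for some diffeomorphism $F$ of $M$ fixing $\partial M$ pointwise.
\end{thm}

In particular, on any smooth bounded domain in $\mR^3$, uniqueness and stability hold for all media that are sufficiently close to vacuum in some $C^k$ norm.

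We turn to earlier work. For isotropic media, uniqueness at one frequency is due to Ola, P\"aiv\"arinta and Somersalo \cite{OPS}. This was extended in \cite{KSU} to coefficients in a known admissible conformal class. Media with scalar impedance were determined in the time domain in \cite{KLS}, with no condition on the geodesics, by the boundary control method of Belishev \cite{B}. We use that theorem to pass from Theorem \ref{thm:stability} to Theorem \ref{thm:main}. For independent tensors, boundary determination is studied in \cite{HT}. Polarization tomography \cite{NS} treats an asymptotic regime where the anisotropy is of the order of the wavelength. The smooth anisotropic Calder\'on problem was recently solved in \cite{OA}. At zero frequency the Maxwell system formally splits into two such problems, each with its own unknown diffeomorphism, so this does not determine the pair $(\eps,\mu)$. We do not use that result.

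For the scalar wave equation, Stefanov and Uhlmann proved H\"older stability near the Euclidean metric \cite{SU2} and near generic simple metrics \cite{SU3}, and used backscattering to recover a sound speed close to a constant \cite{SU1}. The strategy of combining a high frequency estimate with injectivity of a linearization is familiar from their work. Our proof involves no ray transform, and so applies to every simple metric. The gauge condition follows \cite{CDS}, and the rescaling argument is modeled on Simon's proof of the Schauder estimates \cite{S}. A linearized boundary control method for a scalar equation appears in \cite{OYY}.

The paper is organized as follows. Section \ref{sec:notation} fixes notation, and Section \ref{sec:reduction} contains Step 1. The linearized problem is solved in Section \ref{sec:linear}. Steps 3 and 4 occupy Sections \ref{sec:propagation} and \ref{sec:solutions}, and the three theorems are proved in Section \ref{sec:recovery}. The appendices collect the facts on the direct problem and on unique continuation that we need.

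\section{Notation and identities} \label{sec:notation}

We write $u = (E,H)$ and $u' = (E',H')$ for pairs of $1$-forms, and
\begin{equation*}
A u = A_m u = (\eps^{-1} dH, -\mu^{-1} dE),
\end{equation*}
so that \eqref{maxwell_time} becomes $\partial_t u = Au$. Let $u \odot u'$ be the pair formed by the symmetric parts of $E \otimes E'$ and $H \otimes H'$. If $f = (f_{\eps},f_{\mu})$ is a pair of symmetric maps from $1$-forms to $2$-forms, possibly with distribution coefficients, we use the bilinear pairing
\begin{equation*}
f[u,u'] = \br{f, u \odot u'} = \int E' \wedge f_{\eps} E + H' \wedge f_{\mu} H.
\end{equation*}
Thus $m[u,\bar{u}']$ is the energy inner product. Stokes' theorem gives
\begin{equation} \label{stokes}
m[Au,u'] + m[u,Au'] = \int_{\partial M} H \wedge E' + H' \wedge E.
\end{equation}

The infinitesimal changes of coordinates are the Lie derivatives $\Lie_V m = (\Lie_V \eps, \Lie_V \mu)$. At the vacuum medium in $\mR^3$, both components equal
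\begin{equation} \label{flat_lie}
G_0 V = (\mathrm{div}\, V) I - \nabla V - (\nabla V)^t.
\end{equation}
The symbol of $G_0$ is injective at every real $k \neq 0$.

In the rest of this section we work on a closed connected oriented $3$-manifold $N$. If $B = \mu H$ is closed, then $\Lie_V(H \wedge B) = 2 H \wedge d\iota_V B - H \wedge (\Lie_V \mu) H$, where $\iota_V$ is the interior product. Hence
\begin{equation} \label{lie_identity}
2 \int_N dH \wedge \iota_V B = \int_N H \wedge (\Lie_V \mu) H.
\end{equation}
The same holds with $E$, $\eps$ and $D = \eps E$, and $V$ may be a distribution.

On $N$ the operator $A$ is skew-adjoint. The group $S(t) = e^{tA}$ acts on smooth fields and on distributions, and depends continuously on $m$. If $m$ has scalar impedance, supports propagate with at most unit speed in the metric $g$.

Fix a medium $m_0$ of the form \eqref{scalar} on $N$. Let $d$ act on pairs of functions, with squared norm $\int (\alpha^{-1} \abs{\varphi_1}^2 + \alpha \abs{\varphi_2}^2) \,dV_g$, and let $d^*$ be its adjoint for the energy inner product of $m$. The operator
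\begin{equation*}
L = L_m = -A^2 + dd^*
\end{equation*}
is elliptic, self-adjoint and nonnegative. For $m = m_0$ its principal symbol is $\abs{\xi}_g^2 I$. Since $Ad = 0$ and $d^*A = 0$, it commutes with $A$ and equals $-A^2$ on the range of $A$. A solution of $\partial_t u = Au$ with $d^*u = 0$ satisfies $(\partial_t^2 + L) u = 0$. The orthogonal projection onto $(\ker A)^{\perp}$ is the pseudodifferential operator $\Pi = -A^2 L^{-1}$, where $L^{-1}$ is the Green operator.

We will measure differences of media in the Zygmund space $C^{-1/2} = B^{-1/2}_{\infty,\infty}$, for which we refer to \cite[Chapter 13]{T}. In a chart its norm is $\sup_{j \geq 0} 2^{-j/2} \norm{\Delta_j f}_{L^{\infty}}$, where $\Delta_j$ are Littlewood--Paley projections. Splitting a test function at frequency $1/h$ gives, for $0 < h \leq 1$,
\begin{equation} \label{duality}
\abs{\br{f,\varphi}} \leq C h^{-1/2} \norm{f}_{C^{-1/2}} \norm{\varphi}_{1,h}, \qquad \norm{\varphi}_{1,h} = \norm{\varphi}_{L^1} + h \norm{\nabla \varphi}_{L^1}.
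\end{equation}

\begin{lemma} \label{lemma:concentration}
Suppose that $\norm{f_n}_{C^{-1/2}(N)} = 1$ and $f_n \to 0$ as distributions. Along a subsequence there are $x_n \to x_0$ and $h_n \to 0$ such that, in coordinates near $x_0$,
\begin{equation*}
\tilde{f}_n(y) = h_n^{1/2} f_n(x_n + h_n y)
\end{equation*}
converges to a distribution $\tilde{f} \neq 0$ on $\mR^3$. Moreover,
\begin{equation} \label{homogeneous}
\abs{\br{\tilde{f},\varphi}} \leq C r^{-1/2} \norm{\varphi}_{1,r} \quad \text{for all } r > 0.
\end{equation}
\end{lemma}
\begin{proof}
For a fixed coordinate cutoff $\beta$ and along a subsequence, there are $j_n$ and $x_n$ with $2^{-j_n/2} \abs{\Delta_{j_n}(\beta f_n)(x_n)} \geq c > 0$. For fixed $j$ we have $\Delta_j(\beta f_n) \to 0$ uniformly, so $h_n = 2^{-j_n} \to 0$. By \eqref{duality}, the rescalings of $\beta f_n$ satisfy \eqref{homogeneous} for $r \leq 1/h_n$. A subsequence therefore converges weak-$*$ in the dual of $W^{1,1}$. The limit has nonzero pairing with the Littlewood--Paley kernel, so it does not vanish. In particular $x_n$ is bounded, and we may assume that it converges. The limit is then $\beta(x_0)\tilde{f}$. A change of coordinates alters it only by a linear substitution.
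\end{proof}

\section{Reduction to an integral identity} \label{sec:reduction}

The first lemma holds for any two media on $M$.

\begin{lemma} \label{lemma:identity}
Let $u$ and $v$ be smooth solutions of \eqref{maxwell_time} in $\mR \times M$ for $m_1$ and $m_2$, respectively. Suppose that $u = 0$ for $t \leq -T_1$ and $v = 0$ for $t \geq T_1$. If $\tau \geq 2T_1 + 2$ and $J = [-T_1-1,T_1+1]$, then
\begin{equation*}
\Big\lvert \int_{\mR} (m_1-m_2)[u,v] \,dt \Big\rvert \leq C e_{\tau}(m_1,m_2) \norm{u}_{C^3(J \times M)} \norm{v}_{C^0(J \times M)},
\end{equation*}
where $C$ depends only on $M$ and $T_1$.
\end{lemma}
\begin{proof}
Let $u_1 = (E_1,H_1) = \int_{-\infty}^t u$, and write $v = (E',H')$. Let $u_2$ be the solution for $m_2$ that has boundary value $i^*E_1$ and vanishes in the past. Then $w = u_1 - u_2$ satisfies $\partial_t w = A_{m_2} w - m_2^{-1}(m_1-m_2)\partial_t u_1$. Integrating the derivative of $m_2[w,v]$ and using \eqref{stokes}, we obtain
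\begin{equation} \label{int_id}
\int_{\mR} (m_1-m_2)[\partial_t u_1,v] \,dt = \int_{\mR} \int_{\partial M} (R_{m_1}-R_{m_2})(i^*E_1) \wedge i^*E' \,dt.
\end{equation}
By causality we may cut off $i^*E_1$ after time $T_1$. A translation in time gives the estimate.
\end{proof}

From now on $m_0$ is a fixed loop-free medium. In the complete manifold of the definition, take a smooth compact connected domain whose interior contains the closed $(T+2)$-neighborhood of $M$. We double this domain, smooth the metric near the seam, and extend $\alpha$. The result is a closed manifold $N \supseteq M$ on which $m_0$ has scalar impedance. Every unit speed geodesic of $N$ with $\gamma(0) \in M$ satisfies
\begin{gather}
\gamma(t) \notin M \quad \text{for } T \leq \abs{t} \leq T+1, \label{escape} \\
\gamma(t) \neq \gamma(-t) \quad \text{if } 0 < \abs{t} \leq T+1 \text{ and } \gamma(t) \in M. \label{noloop}
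\end{gather}
A medium $m$ near $m_0$ is extended to $N$ by applying a continuous linear extension operator to $m - m_0$. The extensions of two media need not agree outside $M$.

Next we fix the gauge. Let $GV = \Lie_V \mu_0$, and let $G^*$ be its formal adjoint with respect to $g$. The operator $G^*G$ is strongly elliptic. If $GV = 0$, then $V$ is a Killing field of $\alpha^2 g$, and a Killing field that vanishes on a hypersurface is zero. Hence the Dirichlet problem for $G^*G$ in $M$ is uniquely solvable.

\begin{lemma} \label{lemma:gauge}
For each medium $m = (\eps,\mu)$ near $m_0$ there is a smooth diffeomorphism $F_m$ of $M$, fixing $\partial M$ pointwise, such that $G^*(F_m^*\mu - \mu_0) = 0$ in $M$. If $m \to m_0$, then $F_m$ tends to the identity in $C^{\infty}$.
\end{lemma}
\begin{proof}
Let $k \geq 2$. For a small vector field $V \in C^{k,1/2}(M)$ vanishing on $\partial M$, the map $F(x) = \exp_x V(x)$ is a diffeomorphism of $M$. The map
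\begin{equation*}
(V,\mu) \mapsto G^*(F^*\mu - \mu_0) \in C^{k-2,1/2}(M), \qquad \mu \in C^{k+3}(N),
\end{equation*}
is $C^1$ near $(0,\mu_0)$, and its derivative in $V$ at this point is $G^*G$. The implicit function theorem with $k = 2$ gives a unique small zero $V$. It solves a quasilinear elliptic Dirichlet problem, so it is smooth when $\mu$ is. The same theorem for larger $k$, together with uniqueness, gives the convergence.
\end{proof}

\section{Uniqueness for the linearized problem} \label{sec:linear}

In this section $A$, $S(t)$ and $\Pi$ refer to $m_0 = (\eps,\mu)$. We put $U = N \smallsetminus M$, and $C^{\infty}$ denotes the space of smooth pairs of $1$-forms on $N$.

\begin{prop} \label{prop:linear}
Let $f = (f_{\eps},f_{\mu})$ have distribution coefficients supported in $M$. Suppose that
\begin{equation} \label{linear_hyp}
\int_0^t f[AS(s)\varphi, AS(s-t)\varphi'] \,ds = 0
\end{equation}
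for all $t > 0$ and all $\varphi, \varphi' \in C^{\infty}_c(U)$. Then $f = \Lie_V m_0$ for a distributional vector field $V$ supported in $M$.
\end{prop}

By symmetry \eqref{linear_hyp} also holds for $t < 0$. We will show that $f[u,u]$ is the time derivative of a local quadratic functional of the field, and then identify this functional as a momentum. We begin with controllability. Part (b) below is the usual argument of geometric control theory \cite{BLR}.

\begin{lemma} \label{lemma:control}
(a) Let $O \subseteq U$ be open and nonempty, and let $s > 0$. Every $a \in C^{\infty}$ supported in $\{\dist(\,\cdot\,,O) < s\}$ lies in the $C^{\infty}$ closure of
\begin{equation*}
(\ker A \cap C^{\infty}) + \mathrm{span} \{ S(t)\varphi \,;\, \abs{t} < s, \ \varphi \in C^{\infty}_c(O) \}.
\end{equation*}

(b) Every $a \in C^{\infty}$ can be written as a finite sum
\begin{equation} \label{representation}
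a = a_0 + \sum_j S(t_j) \varphi_j, \qquad A a_0 = 0, \quad \varphi_j \in C^{\infty}_c(U).
\end{equation}
\end{lemma}
\begin{proof}
Let $v_0$ be a distribution annihilating the space in (a), for the pairing $m_0[\,\cdot\,,\,\cdot\,]$. Gradients lie in $\ker A$, so $d^*v_0 = 0$. Thus $v = S(t)v_0$ solves $(\partial_t^2 + L)v = 0$, and it vanishes in $(-s,s) \times O$. By Theorem \ref{thm:tataru}, $v_0 = 0$ in $\{\dist(\,\cdot\,,O) < s\}$. The Hahn--Banach theorem gives (a).

Let $\mathcal{R}$ be the space of sums \eqref{representation}. It is dense, by (a) with $s$ large. By \eqref{escape} there is a cutoff $\zeta$, equal to $1$ near $M$, such that no geodesic of length $T$ has both endpoints in $\supp(\zeta)$. By propagation of singularities for $\partial_t^2 + L$, the operator
\begin{equation*}
K = S(T) \zeta S(-T) \Pi \zeta
\end{equation*}
is smoothing. For every $a \in C^{\infty}$ we have
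\begin{equation*}
a - Ka = (I-\Pi)\zeta a + (1-\zeta) a + S(T)(1-\zeta)S(-T)\Pi\zeta a \in \mathcal{R}.
\end{equation*}
The range of $I-K$ in $C^{\infty}$ is closed and has finite codimension. Hence $\mathcal{R}$ is closed, and (b) follows.
\end{proof}

\begin{lemma} \label{lemma:local_form}
Assume \eqref{linear_hyp}. There is a differential operator $X$, with distribution coefficients supported in $M$, such that $Q(a,a') = m_0[Xa,a']$ is symmetric, vanishes if $Aa = 0$, and satisfies
\begin{equation} \label{derivative}
Q(Aa,a') + Q(a,Aa') = f[Aa,Aa'], \qquad a, a' \in C^{\infty}.
\end{equation}
\end{lemma}
\begin{proof}
For $a$ as in \eqref{representation} and $a' \in C^{\infty}$, put
\begin{equation} \label{q_definition}
Q(a,a') = \sum_j \int_0^{t_j} f[AS(s)\varphi_j, AS(s-t_j)a'] \,ds.
\end{equation}
This is continuous in $a'$ and vanishes if $Aa' = 0$. A change of variables shows that
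\begin{multline*}
Q(S(t)\varphi, S(t')\varphi') - Q(S(t')\varphi', S(t)\varphi) \\
= \int_0^{t-t'} f[AS(s)\varphi, AS(s-t+t')\varphi'] \,ds = 0.
\end{multline*}
Thus $Q(a,a') = Q(a',a)$ for any representations of $a$ and $a'$. Since every $a'$ has a representation, \eqref{q_definition} does not depend on the one chosen for $a$. So $Q$ is a symmetric, separately continuous bilinear form on $C^{\infty}$, and it has a distribution kernel. Taking $t_j = 0$ shows that the kernel is supported in $M \times M$. Formula \eqref{q_definition} also gives
\begin{equation*}
Q(S(t)a,S(t)a') - Q(a,a') = \int_0^t f[AS(s)a,AS(s)a'] \,ds,
\end{equation*}
which implies \eqref{derivative}.

It remains to show that the kernel is supported on the diagonal. Let $x \neq y$. The functions $\dist(x,\,\cdot\,)$ and $\dist(y,\,\cdot\,)$ cannot agree on $U$. Indeed, at a point of $U$ where both are smooth, their value and gradient would determine the same endpoint $x = y$. After interchanging $x$ and $y$ if necessary, we thus find a ball $O \subseteq U$ and $s > 0$ with
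\begin{equation*}
\dist(x,O) < s < \dist(y,O).
\end{equation*}
Let $a'$ be supported in $\{\dist(\,\cdot\,,O) > s\}$. If $\varphi \in C^{\infty}_c(O)$ and $\abs{t} < s$, the two fields in the integral defining $Q(S(t)\varphi,a')$ have disjoint supports, by finite speed of propagation. Lemma \ref{lemma:control}(a) now gives $Q(a,a') = 0$ for all $a$ supported near $x$.
\end{proof}

\begin{lemma} \label{lemma:order}
The operator $X$ has order at most two.
\end{lemma}
\begin{proof}
By \eqref{derivative} we have $[X,A] = -A m_0^{-1} f A$, which has order at most two. Suppose that $X$ has order $r \geq 3$. We use coordinate frames, and form symbols by replacing $\partial_j$ with $\xi_j$. Let $x_r$ and $x_{r-1}$ be the two leading terms of the symbol of $X$, and let $\sigma$ be the symbol of $A$, which is linear in $\xi$. Then
\begin{equation} \label{symbol_equations}
[x_r,\sigma] = 0, \qquad [x_{r-1},\sigma] + \partial_{\xi} x_r \cdot \partial_x \sigma - \partial_{\xi} \sigma \cdot \partial_x x_r = 0.
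\end{equation}
For $\xi \neq 0$ the matrix $\sigma$ is diagonalizable, with eigenvalues $0, \pm\abs{\xi}_g$ and smooth eigenprojections $\pi_0, \pi_{\pm}$. These commute with $x_r$. Also $x_r \pi_0 = 0$, because $X$ annihilates gradients.

Write $\equiv$ for equality modulo linear combinations, with smooth coefficients, of the entries of $x_r$. For any first derivative $\partial$ we then have $[\partial x_r,\pi_{\pm}] \equiv 0$ and $(\partial x_r)\pi_0 \equiv 0$. Moreover, $\pi_{\pm} (\partial \sigma) \pi_{\pm} = \pm (\partial \abs{\xi}_g) \pi_{\pm}$. Multiplying the second equation in \eqref{symbol_equations} on both sides by $\pi_{\pm}$ removes $x_{r-1}$ and gives $(\mathcal{H} x_r)\pi_{\pm} \equiv 0$, where $\mathcal{H}$ is the Hamilton vector field of $\abs{\xi}_g$. Therefore $\mathcal{H} x_r \equiv 0$.

This is a homogeneous linear ordinary differential equation with smooth coefficients along the geodesic flow. Hence the support of $x_r$ in $T^*N \smallsetminus 0$ is invariant under the flow. It lies over $M$, so it is empty by \eqref{escape}. This contradicts the choice of $r$.
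\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Let $Y$ be one of the four blocks of $m_0 X$. It maps $1$-forms to $2$-forms, has order at most two, and satisfies $Yd = 0$ and $dY = 0$. We claim that $Y = dWd$ for a unique bundle map $W$ from $2$-forms to $1$-forms, with distribution coefficients supported in $M$.

In coordinates, let $y(\xi)$ be the quadratic part of the symbol of $Y$, and let $[\xi]$ be the matrix of the cross product with $\xi$. Since $y(\xi)\xi = 0$, we have $y(\xi) = z(\xi)[\xi]$ with $z$ linear. Since $\xi^t y(\xi) = 0$, we have $\xi^t z(\xi) = (w \cdot \xi)\xi^t$ for some vector $w$. Hence $z(\xi) = (w \cdot \xi) I + [\xi] W'$ for some matrix $W'$. As $(w \cdot \xi)[\xi] = -[\xi][w][\xi]$, this gives $y(\xi) = [\xi] W [\xi]$. The matrix $W$ is uniquely determined by $y$, so it is globally defined and supported in $M$. The same argument shows that the linear part of the symbol of $Y - dWd$ is $c[\xi]$ with $c$ scalar. The operator $Y - dWd - c\,d$ has order zero and annihilates gradients, so it vanishes. Finally, $dY = 0$ gives $dc = 0$, and $c = 0$ in $U$. This proves the claim.

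For $a = (a_1,a_2)$ write $Aa = (E,H)$ and $(D,B) = (\eps E,\mu H) = (da_2,-da_1)$. By the claim,
\begin{equation*}
Q(a',a) = \int_N D' \wedge (W_{11} D + W_{12} B) + B' \wedge (W_{21} D + W_{22} B),
\end{equation*}
where $W_{21}$ is the transpose of $W_{12}$. An antisymmetric map from $2$-forms to $1$-forms is an interior product. We may therefore write $W_{12} = \iota_V + W_0$ and $W_{21} = -\iota_V + W_0$, with $W_0$ symmetric and $V$ supported in $M$.

Put $f' = f - \Lie_V m_0$. We use \eqref{derivative} with $a' = a$, first when $D = 0$ and then when $B = 0$. By \eqref{lie_identity}, we obtain
\begin{align}
2\int_N dH \wedge W_0 B &= \int_N H \wedge f_{\mu}' H, \label{magnetic} \\
-2\int_N dE \wedge W_0 D &= \int_N E \wedge f_{\eps}' E \label{electric}
\end{align}
for all exact forms $B$ and $D$.

In a chart, fix $\xi \neq 0$ and an oriented orthonormal coframe $e_1,e_2,e_3$ with $e_3$ proportional to $\xi \cdot dx$. There are compactly supported exact forms
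\begin{equation*}
B = e^{i\lambda x \cdot \xi}(\beta *e_1 + O(\lambda^{-1})), \qquad B' = e^{-i\lambda x \cdot \xi}(\beta' *e_2 + O(\lambda^{-1})),
\end{equation*}
where $\beta, \beta'$ are arbitrary test functions and the remainders are measured in $C^{\infty}$. We insert them in the polarized form of \eqref{magnetic}. The term of order $\lambda$ gives
\begin{equation*}
(*e_1) \wedge W_0 (*e_1) + (*e_2) \wedge W_0 (*e_2) = 0.
\end{equation*}
Viewing $W_0$ as a symmetric form on covectors, this says that $W_0(\xi,\xi) = \abs{\xi}_g^2 \,\tr_g W_0$ for all $\xi$. Taking the trace gives $\tr_g W_0 = 0$, and so $W_0 = 0$. The right hand sides of \eqref{magnetic} and \eqref{electric} therefore vanish. Testing them in the same way, with $e_2$ replaced by $e_1$, gives $f' = 0$.
\end{proof}

\section{Propagation estimates} \label{sec:propagation}

We now consider a sequence of systems whose symbols converge to a scalar, together with a sequence of semiclassical parameters $h = h_n \to 0$. No relation between the two rates of convergence is assumed. We refer to \cite{DS} and \cite{Z} for the semiclassical calculus. All estimates in it depend on finitely many symbol seminorms, so they are uniform over bounded families.

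Let $N'$ be either $N$ or $\mR^3$, and let $Z \subseteq T^*N'$ be compact. A bounded sequence $w_n \in L^2(N';\mC^6)$ is \emph{localized on} $Z$ if
\begin{equation*}
\norm{\Op_h(q) w_n}_{L^2} = O(h^{\infty})
\end{equation*}
for every smooth scalar symbol $q$ that vanishes near $Z$ and is constant outside a compact set.

\begin{prop} \label{prop:propagation}
Let $P_n = \Op_h(p_n) + O(h^{\infty})$ be self-adjoint on $L^2(N';\mC^6)$. Assume that the matrix symbols $p_n$ are uniformly bounded with all derivatives, and uniformly rapidly decreasing in $\xi$ if $N' = N$. Suppose that $p_n \to p_0 I$ locally in $C^{\infty}$, where $p_0$ is real, compactly supported in $\xi$, and independent of $x$ if $N' = \mR^3$. Let $\Phi_t$ be the Hamilton flow of $p_0$.

Suppose that $ih\partial_t u_n = P_n u_n + O(h^{\infty})$ in $L^2$, uniformly for $\abs{t} \leq T'$, and that $u_n(0)$ is localized on $Z$. If $t_n \to t$ in $[-T',T']$, then $u_n(t_n)$ is localized on $\Phi_t(Z)$.
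\end{prop}
\begin{proof}
We use H\"ormander's positive commutator method, and consider positive times. Let $\rho_0 \geq 0$ be smooth, equal to $1$ outside a compact set, and with zero set $Z$. For $\delta > 0$ put $\rho = \rho_0 \circ \Phi_{-t} - \delta t$. The differential of $\rho$ in $(x,\xi)$ has compact support. Hence, for large $n$, the Hermitian part of
\begin{equation} \label{escape_function}
\partial_t \rho + \{p_n,\rho\} = -\delta I + \{p_n - p_0 I,\rho\}
\end{equation}
is negative definite.

We claim that for every $j \geq 0$, and every bounded nondecreasing smooth function $\beta$ supported in $(0,\infty)$,
\begin{equation} \label{induction}
\sup_{0 \leq t \leq T'} \norm{\Op_h(\beta(\rho)) u_n(t)}_{L^2}^2 = O(h^j).
\end{equation}
For $j = 0$ this follows from self-adjointness. Assume it for some $j$, and choose another such function $\beta_1$ equal to $1$ near $\supp(\beta)$. The symbol $q = \beta(\rho)^2$ is scalar. Thus $\Op_h(\partial_t q) + \frac{i}{h}[P_n,\Op_h(q)]$ has principal symbol $2\beta(\rho)\beta'(\rho)$ times \eqref{escape_function}, and it is microsupported in $\supp(q)$. The sharp G{\aa}rding inequality for systems gives
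\begin{equation*}
\frac{d}{dt} \mathrm{Re}\,(\Op_h(q) u_n, u_n)_{L^2} \leq Ch \norm{\Op_h(\beta_1(\rho)) u_n}_{L^2}^2 + O(h^{\infty}) = O(h^{j+1}).
\end{equation*}
The inner product is $O(h^{\infty})$ at $t = 0$. By the composition formula and the induction hypothesis, it differs from $\norm{\Op_h(\beta(\rho))u_n}_{L^2}^2$ by $O(h^{j+1})$. This proves \eqref{induction}.

If a symbol vanishes near $\Phi_t(Z)$, then for small $\delta$ and large $n$ the function $\rho(t_n,\,\cdot\,)$ is bounded below by a positive constant on its support. The proposition now follows from \eqref{induction}.
\end{proof}

Suppose in addition that $u_n(t)$ is bounded in all the semiclassical Sobolev spaces $H^k_h$. By interpolation, $u_n(t_n)$ is then $O(h^{\infty})$ with all derivatives outside any neighborhood of the projection of $\Phi_t(Z)$ to $N'$. Since the proposition applies to every subsequence, this bound is uniform for $t$ in compact sets.

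\section{Construction of solutions} \label{sec:solutions}

Let $m_n^+$ and $m_n^-$ be media converging to $m_0$ in $C^{\infty}(N)$. Let $x_n \to x_0 \in M$ and $h = h_n \to 0$. We choose coordinates near $x_0$ in which $g(x_0)$ is Euclidean and $dV_g = dx$, and a cutoff $\zeta_0$ in this chart with $\zeta_0 = 1$ near $x_0$. After multiplying $E$ and $H$ by constants we may assume that $\alpha(x_0) = 1$, so that $m_0(x_0)$ is the vacuum.

Given an open cone $\Gamma \subseteq \mR^3 \smallsetminus \{0\}$, consider the vacuum solutions
\begin{equation} \label{free}
U^{\pm}(s,y) = \int e^{i(y \cdot \xi \mp s\abs{\xi})} a^{\pm}(\xi) \,d\xi,
\end{equation}
where $a^{\pm} \in C^{\infty}_c(\Gamma;\mC^6)$ takes its values in the polarization space
\begin{equation*}
\mathcal{P}^{\pm}(\xi) = \{ (E, \pm \abs{\xi}^{-1}\xi \times E) \,;\, E \in \mC^3, \ \xi \cdot E = 0 \}.
\end{equation*}
If $\Gamma$ is narrow, $U^+$ and $U^-$ travel in nearly opposite directions. The next result reproduces their product in the media $m_n^{\pm}$.

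\begin{thm} \label{thm:solutions}
For every $k_0 \in \mR^3 \smallsetminus \{0\}$ there are an open cone $\Gamma \ni k_0$ and a cutoff $\zeta$, equal to $1$ near $M$, with the following property. For any $U^{\pm}$ as in \eqref{free} there are smooth fields $u_n^{\pm}$ on $\mR \times N$ such that:

\smallskip
\noindent (a) $u_n^{\pm}$ solves \eqref{maxwell_time} for $m_n^{\pm}$ in $\mR \times M$, and vanishes for $\pm t \leq -T-1$. Its $C^3$ norm on bounded time intervals is at most a fixed power of $1/h$.

\smallskip
\noindent (b) The products $\Psi_n(t) = \zeta\, u_n^+(t) \odot u_n^-(t)$ satisfy
\begin{equation*}
\norm{\Psi_n(t)}_{1,h} \leq C (1 + \abs{t}/h)^{-2},
\end{equation*}
with $C$ independent of $n$ and $t$.

\smallskip
\noindent (c) For fixed $s$ one has $\norm{(1-\zeta_0^2)\Psi_n(hs)}_{1,h} \to 0$, and
\begin{equation*}
h^3 (\zeta_0^2 \Psi_n)(hs, x_n + h\,\cdot\,) \to U^+(s) \odot U^-(s) \quad \text{in } W^{1,1}(\mR^3).
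\end{equation*}
\end{thm}
\begin{proof}
Let $\gamma_{\xi}$ be the unit speed geodesic of $g$ leaving $x_0$ in the direction $\xi$. We take $\Gamma$ so narrow that $\xi \cdot \xi' > 0$ for $\xi, \xi' \in \Gamma$. We then shrink $\Gamma$ and $\supp(\zeta)$ so that, for all $\xi, \xi' \in \Gamma$,
\begin{gather}
\gamma_{\xi}(t) \notin \supp(\zeta) \quad \text{for } T \leq \abs{t} \leq T+1, \label{escape2} \\
\gamma_{\xi}(t) \neq \gamma_{\xi'}(-t) \quad \text{if } 0 < \abs{t} \leq T+1 \text{ and } \gamma_{\xi}(t) \in \supp(\zeta). \label{noloop2}
\end{gather}
For $\abs{t}$ below the injectivity radius \eqref{noloop2} is automatic. The remaining conditions can be arranged by \eqref{escape}, \eqref{noloop} and compactness.

\smallskip
\emph{The wave packets.} Fix a sign, and write $A$ and $L$ for the operators of $m_n^{\pm}$. An oriented $3$-manifold is parallelizable. Using convergent orthonormal frames, we may therefore identify the energy spaces with $L^2(N;\mC^6)$.

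Choose $\chi \in C^{\infty}_c(\{\pm\lambda > 0\})$ with $\chi(\pm\abs{\xi}) = 1$ near $\supp(a^{\pm})$, and a real $\psi \in C^{\infty}_c((0,\infty))$ with $\psi(\lambda^2) = \abs{\lambda}$ near $\supp(\chi)$. Write $\chi(\lambda) = \lambda \chi_1(\lambda^2) + \lambda^2 \chi_2(\lambda^2)$ with $\chi_j \in C^{\infty}_c((0,\infty))$. Then
\begin{equation*}
\chi(ihA) = ihA \chi_1(h^2L) - h^2A^2 \chi_2(h^2L).
\end{equation*}
By the functional calculus for the elliptic operator $L$, both $\chi(ihA)$ and $P_n = \pm\psi(h^2L)$ are semiclassical pseudodifferential operators, with uniformly bounded symbols that decrease rapidly in $\xi$. The symbols of $P_n$ converge to the scalar $p_0 = \pm\psi(\abs{\xi}_g^2)$. Define
\begin{equation*}
v_n^{\pm}(t) = e^{tA} \chi(ihA) \Big[ h^{-3/2} \zeta_0(x)\, U^{\pm}\Big(0,\frac{x-x_n}{h}\Big) \Big].
\end{equation*}
This is an exact solution of \eqref{maxwell_time}, bounded in every $H^k_h$. On the range of $\chi(ihA)$ we have $ihA = P_n$, so
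\begin{equation*}
ih\partial_t v_n^{\pm} = P_n v_n^{\pm}.
\end{equation*}
The initial data are localized on $\{x_0\} \times \supp(a^{\pm})$. By Proposition \ref{prop:propagation}, $v_n^{\pm}(t)$ is $O(h^{\infty})$ away from the set
\begin{equation} \label{ray_set}
\{ \gamma_{\xi}(\pm t) \,;\, \xi \in \supp(a^{\pm}) \}.
\end{equation}

\smallskip
\emph{Short times.} It follows that, on a fixed small time interval, $\zeta_0 v_n^{\pm}$ solves the equation with $P_n$ replaced by $\zeta_0 P_n \zeta_0$, up to $O(h^{\infty})$. Let $p_n$ be the Weyl symbol of this operator on $\mR^3$. Take any sequence $\ell = \ell_n \to 0$ with $\ell \geq h$, and put
\begin{equation*}
w_n^{\pm}(s,y) = \ell^{3/2} (\zeta_0 v_n^{\pm})(\ell s, x_n + \ell y), \qquad \tilde{h} = h/\ell.
\end{equation*}
For bounded $s$ we have
\begin{equation} \label{rescaled}
i\tilde{h}\partial_s w_n^{\pm} = \Op_{\tilde{h}}\big(p_n(x_n + \ell y,\xi)\big) w_n^{\pm} + O(h^{\infty}).
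\end{equation}
The symbols here are bounded with all derivatives, and converge locally to $\pm\psi(\abs{\xi}^2)I$.

First let $\ell = h$. The operators in \eqref{rescaled} are then uniformly bounded on $H^1(\mR^3)$ and converge strongly. The same is true of the rescalings of $\chi(ihA)$, whose limit fixes $U^{\pm}(0)$. Therefore
\begin{equation} \label{convergence}
w_n^{\pm}(s) \to U^{\pm}(s) \quad \text{in } H^1(\mR^3).
\end{equation}

Next suppose that $\tilde{h} \to 0$. With respect to the parameter $\tilde{h}$, the sequence $w_n^{\pm}(0)$ is localized on $\{0\} \times \supp(a^{\pm})$. We apply Proposition \ref{prop:propagation} to \eqref{rescaled}. For $\abs{s} = 1$, it shows that $w_n^{\pm}(s)$ is $O(\tilde{h}^{\infty})$ in $H^1_{\tilde{h}}$ away from
\begin{equation} \label{caps}
\{ \pm s\xi/\abs{\xi} \,;\, \xi \in \supp(a^{\pm}) \}.
\end{equation}
The two sets \eqref{caps} are disjoint.

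\smallskip
\emph{The product.} We claim that
\begin{equation} \label{product_bound}
(1+\abs{t}/h)^2 \,\norm{\zeta\, v_n^+(t) \odot v_n^-(t)}_{1,h} \leq C, \qquad \abs{t} \leq T+1.
\end{equation}
Otherwise the left hand side tends to infinity along a subsequence, at times $t_n \to t$. The norm in \eqref{product_bound} is bounded by the Cauchy--Schwarz inequality, so $\abs{t_n}/h \to \infty$. If $t \neq 0$, the norm is $O(h^{\infty})$ by \eqref{noloop2} and \eqref{ray_set}. If $t = 0$, we take $\ell = \abs{t_n}$, and \eqref{caps} shows that the norm is $O((h/\abs{t_n})^{\infty})$. Both cases give a contradiction.

\smallskip
\emph{The cutoff in time.} Let $\vartheta^{\pm}(t)$ be smooth, equal to $0$ for $\pm t \leq -T-1$ and to $1$ for $\pm t \geq -T$. Put $u_n^{\pm} = \vartheta^{\pm} v_n^{\pm} - r_n^{\pm}$, where
\begin{equation*}
(\partial_t - A) r_n^{\pm} = (\vartheta^{\pm})' \zeta v_n^{\pm} \ \text{ in } \mR \times N, \qquad r_n^{\pm} = 0 \ \text{ for } \pm t \leq -T-1.
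\end{equation*}
By \eqref{escape2} and \eqref{ray_set} the source is $O(h^{\infty})$ in $C^{\infty}$. By the energy estimates for symmetric hyperbolic systems, so is $r_n^{\pm}$ on bounded time intervals. Since $\zeta = 1$ on $M$, (a) holds. The product $\Psi_n$ vanishes for $\abs{t} \geq T+1$, so (b) follows from \eqref{product_bound}. Finally, (c) follows from \eqref{ray_set} and \eqref{convergence}.
\end{proof}

\section{Recovering the coefficients} \label{sec:recovery}

We first check that the products $U^+ \odot U^-$ detect all nine components of a perturbation that do not come from a change of coordinates. Let $\mathcal{S}$ be the $12$-dimensional space of pairs $(p,q)$ of complex symmetric $3 \times 3$ matrices. For real $k \neq 0$, let $\mathcal{G}_k \subseteq \mathcal{S}$ be the $3$-dimensional space of pairs with
\begin{equation*}
p = q = (V \cdot k) I - k \otimes V - V \otimes k, \qquad V \in \mC^3.
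\end{equation*}

\begin{lemma} \label{lemma:algebra}
Consider the tensors $u^+ \odot u^-$ with $u^+ \in \mathcal{P}^+(\xi)$ and $u^- \in \mathcal{P}^-(\xi')$, where $\xi + \xi' = k$ and $\abs{\xi} = \abs{\xi'}$. They all annihilate $\mathcal{G}_k$. Those with $\xi$ in any given neighborhood of $k/2$ span the annihilator of $\mathcal{G}_k$.
\end{lemma}
\begin{proof}
We may assume that $k$ is a positive multiple of $e_3$. The directions of $\xi$ and $\xi'$ are $se + ce_3$ and $-se + ce_3$, where $e \perp e_3$ is a unit vector, $c > 0$, and $s^2 + c^2 = 1$. With $\nu = e_3 \times e$, the polarization spaces have the bases
\begin{align*}
\mathcal{P}^+(\xi)&: \quad (\nu, se_3 - ce), \quad (se_3 - ce, -\nu), \\
\mathcal{P}^-(\xi')&: \quad (\nu, se_3 + ce), \quad (se_3 + ce, -\nu).
\end{align*}
Thus $(p,q)$ annihilates the four products if and only if
\begin{gather*}
p_{\nu\nu} + s^2 q_{33} - c^2 q_{ee} = 0, \qquad q_{\nu\nu} + s^2 p_{33} - c^2 p_{ee} = 0, \\
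s(p_{3\nu} - q_{3\nu}) \pm c(p_{e\nu} + q_{e\nu}) = 0.
\end{gather*}
These equations hold on $\mathcal{G}_k$. Conversely, suppose that they hold for all $e$ and all small $s$. Then, for every $e$,
\begin{equation*}
p_{\nu\nu} = q_{ee} = -q_{33}, \qquad q_{\nu\nu} = p_{ee} = -p_{33}, \qquad p_{3\nu} = q_{3\nu}.
\end{equation*}
Hence $p = q$, and the restriction of $p$ to $e_3^{\perp}$ is $-p_{33} I$. This means that $(p,q) \in \mathcal{G}_k$.
\end{proof}

\begin{lemma} \label{lemma:flat}
Let $\tilde{f}$ be an $\mathcal{S}$-valued distribution on $\mR^3$ satisfying \eqref{homogeneous}. Suppose that every $k_0 \neq 0$ lies in an open cone $\Gamma$ such that
\begin{equation} \label{flat_identity}
\int_{\mR} \br{\tilde{f}, U^+(s) \odot U^-(s)} \,ds = 0
\end{equation}
for all $U^{\pm}$ as in \eqref{free}. Then $\tilde{f} = (G_0 V, G_0 V)$, where $\abs{V(y) - V(y')} \leq C \abs{y-y'}^{1/2}$ on $\mR^3$.
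\end{lemma}
\begin{proof}
We may assume that $\Gamma$ is narrow. Then $\int U^+ \odot U^- \,ds = \int e^{iy \cdot k} \Theta(k) \,dk$, where
\begin{equation*}
\Theta(k) = 2\pi \int \delta(\abs{\xi} - \abs{k-\xi}) \, a^+(\xi) \odot a^-(k-\xi) \,d\xi.
\end{equation*}
The argument of the delta function has nonzero gradient in $\xi$ on the support of the integrand. So $\Theta$ is smooth, with compact support away from the origin. The class \eqref{free} is invariant under translations in $y$. Hence \eqref{flat_identity} implies that $\Theta(k) \cdot (\mathscr{F}\tilde{f})(-k) = 0$ as a distribution, where $\mathscr{F}$ is the Fourier transform.

By Lemma \ref{lemma:algebra}, $\Theta(k)$ annihilates $\mathcal{G}_k$ for every $k$. By concentrating $a^+$ and $a^-$ near two points, we can make $\Theta(k_0)$ approximate any of the tensors in that lemma with $\xi$ near $k_0/2$. Thus nine of the functions $\Theta$ form a frame for the annihilator of $\mathcal{G}_k$ near $k_0$. It follows that $\mathscr{F}\tilde{f}$ takes its values in $\mathcal{G}_k = \mathcal{G}_{-k}$ away from the origin.

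Let $\tilde{f}_j$, for integer $j$, be the homogeneous Littlewood--Paley pieces of $\tilde{f}$. By \eqref{homogeneous} we have $\norm{\tilde{f}_j}_{L^{\infty}} \leq C 2^{j/2}$ and $\tilde{f} = \sum_j \tilde{f}_j$. A smooth left inverse of the symbol of $G_0$, homogeneous of degree $-1$, gives $\tilde{f}_j = (G_0 V_j, G_0 V_j)$ with $\norm{V_j}_{L^{\infty}} \leq C 2^{-j/2}$ and $\norm{\nabla V_j}_{L^{\infty}} \leq C 2^{j/2}$. We take $V = \sum_j (V_j - V_j(0))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
Equivalent media have the same response operator. By Lemma \ref{lemma:gauge}, it is therefore enough to prove $\norm{m_1 - m_2}_{C^0} \leq e_{\tau}(m_1,m_2)^{\kappa}$ for media near $m_0$ satisfying $G^*(\mu_j - \mu_0) = 0$ in $M$. Suppose that this fails for every choice of neighborhood, $\tau$ and $\kappa$. Then there are such media $m_n^{\pm} \to m_0$ with
\begin{equation*}
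e_n := e_n(m_n^+,m_n^-) < \norm{m_n^+ - m_n^-}_{C^0(M)}^n.
\end{equation*}

Let $1_M$ be the characteristic function of $M$ in $N$, and put
\begin{equation*}
d_n = \norm{1_M (m_n^+ - m_n^-)}_{C^{-1/2}(N)}, \qquad f_n = d_n^{-1} 1_M (m_n^+ - m_n^-).
\end{equation*}
Then $0 < d_n \to 0$, and $G^* (f_n)_{\mu} = 0$ in the interior of $M$. The differences $m_n^+ - m_n^-$ are bounded in $C^1(M)$. Testing them against bumps of width $r$ supported in $M$, and using \eqref{duality}, we get $\norm{m_n^+ - m_n^-}_{C^0(M)} \leq C(r + r^{-1/2} d_n)$. The choice $r = d_n^{2/3}$ shows that
\begin{equation} \label{data_small}
e_n \leq d_n^{n/2} \quad \text{for large } n.
\end{equation}

\smallskip
\emph{The weak limit vanishes.} After passing to a subsequence, $f_n$ converges as a distribution to some $f \in C^{-1/2}(N)$ supported in $M$. Let $\varphi, \varphi' \in C^{\infty}_c(N \smallsetminus M)$ and $t > 0$, and write $A_n^{\pm}$ for the operators of $m_n^{\pm}$. Define
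\begin{equation*}
u(s) = A_n^+ e^{sA_n^+}\varphi \ \text{ for } s \geq 0, \qquad v(s) = A_n^- e^{(s-t)A_n^-}\varphi' \ \text{ for } s \leq t,
\end{equation*}
and extend both fields by zero in time. By finite speed of propagation, they are smooth solutions in $\mR \times M$. Lemma \ref{lemma:identity} and \eqref{data_small} give $\int_0^t f_n[u,v] \,ds = O(e_n/d_n) \to 0$. The fields converge in $C^{\infty}([0,t] \times N)$, so $f$ satisfies \eqref{linear_hyp}.

By Proposition \ref{prop:linear}, $f = \Lie_V m_0$ with $V$ supported in $M$. Since $G$ has injective symbol and $GV \in C^{-1/2}$, we have $V \in C^{1/2}(N)$. In particular $V = 0$ on $\partial M$. The gauge condition gives $G^*GV = 0$ in the interior of $M$. Hence $V = 0$ by Lemma \ref{lemma:elliptic}(a), and $f = 0$.

\smallskip
\emph{There is no concentration.} We may now apply Lemma \ref{lemma:concentration}. It gives $x_n \to x_0$, $h = h_n \to 0$, and a limit $\tilde{f} \neq 0$. Necessarily $x_0 \in M$, and we use the coordinates of Section \ref{sec:solutions}. We have $\norm{\tilde{f}_n}_{L^{\infty}} = o(h^{1/2}/d_n)$ and $\tilde{f} \neq 0$, so $h \geq d_n^2$ for large $n$. By \eqref{data_small},
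\begin{equation*}
e_n/d_n = O(h^{\infty}).
\end{equation*}

Given $k_0 \neq 0$, take $\Gamma$, $U^{\pm}$ and $u_n^{\pm}$ from Theorem \ref{thm:solutions}. Part (a) of that theorem and Lemma \ref{lemma:identity} give
\begin{equation*}
\int_{\mR} h^{1/2} \br{f_n, \Psi_n(hs)} \,ds = h^{-1/2} \int_{\mR} f_n[u_n^+,u_n^-] \,dt \to 0.
\end{equation*}
By \eqref{duality} and part (b), the integrand on the left is bounded by $C(1+\abs{s})^{-2}$. By \eqref{duality} and part (c), it converges to $\br{\tilde{f}, U^+(s) \odot U^-(s)}$ for each $s$. Thus \eqref{flat_identity} holds, and Lemma \ref{lemma:flat} gives $\tilde{f} = (G_0V,G_0V)$ with $V$ globally H\"older continuous of order $1/2$.

Along a subsequence the sets $(M - x_n)/h$ converge to a set $\Omega$ containing the support of $\tilde{f}$. Since $\tilde{f} \neq 0$, this set is either $\mR^3$ or a closed half-space. The gauge condition passes to the limit, and gives $G_0^*G_0V = 0$ in the interior of $\Omega$. If $\Omega$ is a half-space, then $V$ is a Killing field in its complement. The H\"older bound forces this affine field to be constant, and after subtracting the constant we have $V = 0$ on $\partial\Omega$. In both cases Lemma \ref{lemma:elliptic}(b) shows that $V$ is constant. Hence $\tilde{f} = 0$, which is a contradiction.
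\end{proof}

To prove the global result we use the following theorem from \cite{KLS}.

\begin{thm}[Kurylev, Lassas and Somersalo] \label{thm:kls}
Two media with scalar impedance on $M$ that have the same response operator are equivalent.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that no $\eta$ works. By Theorem \ref{thm:wellposed}, there are then inequivalent media $m_{1,n}, m_{2,n} \in \mathcal{K}$ with the same response operator and with $b(m_{j,n}) \to 0$. We may assume that $m_{j,n} \to m_j \in \mathcal{K}$. The limits have scalar impedance, so they are loop-free.

Apply \eqref{int_id} to the pair $m_{j,n}, m_j$, with fixed compactly supported boundary values $i^*E_1$ and $i^*E'$. The energy bound in Theorem \ref{thm:wellposed} shows that $R_{m_{j,n}} \to R_{m_j}$ weakly. Hence $R_{m_1} = R_{m_2}$, and Theorem \ref{thm:kls} gives a diffeomorphism $F$, fixing $\partial M$ pointwise, with $F^*m_2 = m_1$.

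Both $m_{1,n}$ and $F^*m_{2,n}$ converge to $m_1$, and they have the same response operator. By Theorem \ref{thm:stability} they are equivalent for large $n$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $F$ be the diffeomorphism given by Theorem \ref{thm:main}. Since $F^*\mu_2 = \mu_1$ and both permeabilities are scalar, $F$ is conformal. By Liouville's theorem it is the restriction of a M\"obius transformation. A M\"obius transformation fixing a piece of surface pointwise is the identity, or the reflection in a plane or sphere containing that surface. A reflection would exchange the two sides of $\partial M$. Thus $F$ is the identity.
\end{proof}

\appendix

\section{Wellposedness theory} \label{sec:wellposedness}

The following facts are standard; see for instance \cite{L}.

\begin{thm} \label{thm:wellposed}
Let $m$ be a medium on $M$.

(a) The problem \eqref{maxwell} with prescribed smooth $i^*E$ is uniquely solvable for $\omega \in \mC$ outside a discrete subset of $\mR$, and $\Lambda_m(\omega)$ is meromorphic.

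(b) For smooth boundary data $i^*E$ vanishing in the past, \eqref{maxwell_time} has a unique smooth solution $u$ vanishing in the past. On bounded time intervals, $\partial_t u$ is bounded in $L^2(M)$ locally uniformly in $m$.

(c) If $\Lambda_{m_1} = \Lambda_{m_2}$ on a band, then $R_{m_1} = R_{m_2}$.
\end{thm}
\begin{proof}
Let $A_M$ be the realization of $A$ in $L^2(M)$ with boundary condition $i^*E = 0$. It is skew-adjoint, and has compact resolvent on the orthogonal complement of its kernel \cite{L}. Extend the boundary data to a smooth field $u_0 = (E_0,0)$. The solutions in (a) and (b) are, respectively,
\begin{equation*}
u_0 - (A_M + i\omega)^{-1}(A + i\omega) u_0, \qquad u_0(t) - \int_{-\infty}^t e^{(t-s)A_M} (\partial_s - A) u_0(s) \,ds.
\end{equation*}
These formulas give meromorphy and the energy bound. Smoothness follows from elliptic regularity for div-curl systems, since $d(\eps E) = d(\mu H) = 0$ and the traces $i^*E$ and $i^*(\mu H)$ are smooth.

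In (c), analytic continuation gives $\Lambda_{m_1}(\omega) = \Lambda_{m_2}(\omega)$ for $\mathrm{Im}\,\omega > 0$. For boundary data with compact support in time, the transform $\int e^{i\omega t} u(t) \,dt$ converges for such $\omega$ and solves \eqref{maxwell}. So the two responses have the same transform, and they agree. General data reduce to this case by causality.
\end{proof}

\section{Unique continuation and elliptic uniqueness} \label{sec:ucp}

We use Tataru's theorem \cite{Ta} in its version for principally scalar systems \cite{EINT}. It is applied only to the background medium $m_0$.

\begin{thm} \label{thm:tataru}
Let $L$ be a second order differential operator with smooth coefficients and principal symbol $\abs{\xi}_g^2 I$, acting on a vector bundle over a closed Riemannian manifold $(N,g)$. Suppose that $(\partial_t^2 + L) v = 0$ in $\mR \times N$, and that $v = 0$ in $(-s,s) \times O$, where $O \subseteq N$ is open. Then $v = 0$ in $\{ (t,x) \,;\, \dist(x,O) < s - \abs{t} \}$.
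\end{thm}

This also applies to distribution solutions. Indeed, since $L$ is elliptic, they become smooth after convolution with a test function in $t$.

\begin{lemma} \label{lemma:elliptic}
(a) If $V \in C^{1/2}(M)$ vanishes on $\partial M$ and $G^*GV = 0$ in the interior of $M$, then $V = 0$.

(b) Let $\Omega$ be $\mR^3$ or a closed half-space. Suppose that $\abs{V(y) - V(y')} \leq C\abs{y-y'}^{1/2}$ in $\Omega$, that $G_0^*G_0V = 0$ in the interior, and that $V = 0$ on $\partial\Omega$. Then $V$ is constant.
\end{lemma}
\begin{proof}
(a) Given a test field $\varphi$ in the interior of $M$, let $w \in C^{\infty}(M)$ solve $G^*Gw = \varphi$ with $w = 0$ on $\partial M$. Let $\beta_r$ be a cutoff that vanishes within distance $r$ of $\partial M$, equals $1$ beyond distance $2r$, and has derivatives of order $j$ bounded by $Cr^{-j}$. Then $[G^*G,\beta_r]w$ is $O(r^{-1})$. It is supported in a set of volume $O(r)$ on which $V = O(r^{1/2})$. Thus
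\begin{equation*}
0 = (V, G^*G(\beta_r w))_{L^2} = (V,\varphi)_{L^2} + O(r^{1/2}),
\end{equation*}
and we let $r \to 0$.

(b) In the half-space case we first mollify $V$ in the tangential variables. This preserves the hypotheses, and by the equation it makes $V$ smooth up to the boundary. The local estimates for the Dirichlet problem for a strongly elliptic system with constant coefficients give, after scaling,
\begin{equation*}
\sup_{\Omega \cap \{\abs{y} \leq r\}} \abs{\nabla V} \leq \frac{C}{r} \sup_{\Omega \cap \{\abs{y} \leq 2r\}} \abs{V} \leq C r^{-1/2}
\end{equation*}
for large $r$. Letting $r \to \infty$ finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLR} C.~Bardos, G.~Lebeau, and J.~Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. \textbf{30} (1992), 1024--1065.

\bibitem{B} M.~I. Belishev, \emph{An approach to multidimensional inverse problems for the wave equation}, Dokl. Akad. Nauk SSSR \textbf{297} (1987), 524--527.

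\bibitem{CDS} C.~B. Croke, N.~S. Dairbekov, and V.~A. Sharafutdinov, \emph{Local boundary rigidity of a compact Riemannian manifold with curvature bounded above}, Trans. Amer. Math. Soc. \textbf{352} (2000), 3937--3956.

\bibitem{DS} M.~Dimassi and J.~Sj\"ostrand, \emph{Spectral asymptotics in the semi-classical limit}, Cambridge University Press, 1999.

\bibitem{EINT} M.~Eller, V.~Isakov, G.~Nakamura, and D.~Tataru, \emph{Uniqueness and stability in the Cauchy problem for Maxwell and elasticity systems}, Coll\`ege de France Seminar, Vol.~XIV, Stud. Math. Appl. 31, North-Holland, 2002, 329--349.

\bibitem{HT} S.~Holman and V.~Torega, \emph{Boundary recovery of anisotropic electromagnetic parameters for the time harmonic Maxwell's equations}, arXiv:2303.06688.

\bibitem{KSU} C.~E. Kenig, M.~Salo, and G.~Uhlmann, \emph{Inverse problems for the anisotropic Maxwell equations}, Duke Math. J. \textbf{157} (2011), 369--419.

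\bibitem{KLS} Y.~Kurylev, M.~Lassas, and E.~Somersalo, \emph{Maxwell's equations with a polarization independent wave velocity: direct and inverse problems}, J. Math. Pures Appl. \textbf{86} (2006), 237--270.

\bibitem{L} R.~Leis, \emph{Initial boundary value problems in mathematical physics}, Teubner and Wiley, 1986.

\bibitem{NS} R.~Novikov and V.~Sharafutdinov, \emph{On the problem of polarization tomography: I}, Inverse Problems \textbf{23} (2007), 1229--1257.

\bibitem{OYY} L.~Oksanen, T.~Yang, and Y.~Yang, \emph{Linearized boundary control method for an acoustic inverse boundary value problem}, Inverse Problems \textbf{38} (2022), 114001.

\bibitem{OPS} P.~Ola, L.~P\"aiv\"arinta, and E.~Somersalo, \emph{An inverse boundary value problem in electrodynamics}, Duke Math. J. \textbf{70} (1993), 617--653.

\bibitem{OA} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, September 2026, github.com/openai/math.

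\bibitem{S} L.~Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations \textbf{5} (1997), 391--407.

\bibitem{SU1} P.~Stefanov and G.~Uhlmann, \emph{Inverse backscattering for the acoustic equation}, SIAM J. Math. Anal. \textbf{28} (1997), 1191--1204.

\bibitem{SU2} P.~Stefanov and G.~Uhlmann, \emph{Stability estimates for the hyperbolic Dirichlet to Neumann map in anisotropic media}, J. Funct. Anal. \textbf{154} (1998), 330--358.

\bibitem{SU3} P.~Stefanov and G.~Uhlmann, \emph{Stable determination of generic simple metrics from the hyperbolic Dirichlet-to-Neumann map}, Int. Math. Res. Not. (2005), no.~17, 1047--1061.

\bibitem{Ta} D.~Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations \textbf{20} (1995), 855--884.

\bibitem{T} M.~E. Taylor, \emph{Partial differential equations III: Nonlinear equations}, Springer, 1996.

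\bibitem{Z} M.~Zworski, \emph{Semiclassical analysis}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
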